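# Almost complex hyperbolic Kähler manifolds are bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complete simply connected Kähler $n$-manifold whose holomorphic sectional curvature is within $\varepsilon\le\varepsilon(n)$ of $-4$ is biholomorphic to a domain lying between concentric balls of radii $1-C(n)\varepsilon$ and $1$. Any point can be placed at the centre. The domain need not be biholomorphic to the ball, even when it has a discrete cocompact group of holomorphic isometries.

## 1. Introduction

Let $\mathbb B\subset\mathbb C^n$ be the unit ball with its metric $g_0$ of holomorphic sectional curvature $H=-4$. Motivated by Rauch's sphere theorem, Ni [N] asked whether a Kähler manifold with $H$ close to a negative constant is biholomorphic to a quotient of $\mathbb B$. For noncompact manifolds this cannot hold literally, because small perturbations of the ball have Bergman metrics of almost constant curvature [GK]. The most one can hope for is that the universal cover is a domain close to the ball.

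This is a strong form of Wu's 1967 problem [W]: is a complete simply connected negatively curved Kähler manifold biholomorphic to a bounded domain? The best previous results I know of are the following.

* If the sectional curvature lies between two negative constants, the Bergman, Kobayashi and Kähler–Einstein metrics are equivalent to the given metric (Greene–Wu [GW], Wu–Yau [WY]).
* Bland [Bl] produced bounded holomorphic functions under asymptotic curvature conditions. A preprint of Cao and Shaw [CS] announces nonconstant bounded functions under two-sided bounds when $n\ge3$.
* Almost constant $H$ forces the Chern number ratios of a compact manifold to be close to those of a ball quotient [DS]. It also forces a bounded convex $C^{2,\alpha}$ domain to be strongly pseudoconvex [BGZ].
* For arbitrary two-sided bounds, Wu's problem was answered negatively in 2026 [O]. So some restriction on the pinching is necessary.

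We solve Wu's problem for almost constant $H$, which is equivalent to almost quarter-pinching when $n\ge2$. We assume no asymptotic condition, no bound on derivatives of curvature and no group action.

**Theorem A.** *For every $n$ there are $\varepsilon_n>0$ and $C_n$ with the following property. Let $(M,g)$ be a complete simply connected Kähler $n$-manifold with $|H+4|\le\varepsilon\le\varepsilon_n$. Then for every $o\in M$ there is an injective holomorphic map $\Phi:M\to\mathbb C^n$ with*
$$\Phi(o)=0,\qquad (1-C_n\varepsilon)\,\mathbb B\subset\Phi(M)\subset\mathbb B .$$

For a complex manifold $M$, let $\varepsilon(M)$ be the infimum of $\sup|H+4|$ over complete Kähler metrics. Let $\operatorname{sq}(M)$ be its squeezing constant. This is the supremum of the $\sigma$ such that every $o$ admits a holomorphic embedding with $\Phi(o)=0$ and $\sigma\mathbb B\subset\Phi(M)\subset\mathbb B$, and is $0$ if there is none.

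**Corollary B.**

1. *Every complete (in particular, every compact) Kähler manifold with $|H+4|\le\varepsilon_n$ is covered by a bounded domain in $\mathbb C^n$.*
2. *In Theorem A, the Carathéodory metric, the Kobayashi metric and $g$ agree up to a factor $1+O(\varepsilon)$.*
3. *For simply connected $M$, the numbers $\varepsilon(M)$ and $1-\operatorname{sq}(M)$ are comparable, with constants depending only on $n$, whenever either is sufficiently small.*

Cocompact symmetry does not restore exact rigidity.

**Theorem C.** *For $n\ge2$ and $\varepsilon>0$ there is a complete simply connected Kähler $n$-manifold with $|H+4|\le\varepsilon$ which has a discrete cocompact group of holomorphic isometries and is not biholomorphic to $\mathbb B$.*

The groups in Theorem C have torsion. We do not decide whether a closed *manifold* with almost constant $H$ must be an exact ball quotient.

**Method.** For $n=1$, Theorem A is uniformization, so let $n\ge2$. We construct $n$ holomorphic sections $F$ of $K_M^{-1/(n-1)}$ which, in every local chart, are close to a linear map in a nonisotropic norm. They are built on larger and larger balls. Each extension creates an error $O(\varepsilon)$, but the old error contracts after a linear renormalization, as in a Campanato iteration. The preimages under $F$ of the lines through $0$ are discs, and by adjunction they carry canonical one-forms. Integrating these forms gives $\Phi$.

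## 2. Local geometry

Constants $C,c$ depend only on $n$. Constants $C_R$ may also depend on a radius $R\ge20$, which will be fixed in terms of $n$. We take $\varepsilon$ small after $R$ has been fixed. Geodesic balls in $M$ or $\mathbb B$ are written $B(p,R)$.

On $\mathbb B$, write $d_0$ for the distance, $r_0=\operatorname{artanh}|\zeta|$, $\psi_0=\log\cosh r_0$ and $\zeta=(\zeta_1,\zeta')$. For $a=(\alpha,0)$ with $0\le\alpha<1$, the automorphism
$$\zeta=\gamma_a(\xi)=\Big(\frac{\xi_1+\alpha}{1+\alpha\xi_1},\ \frac{\sqrt{1-\alpha^2}\,\xi'}{1+\alpha\xi_1}\Big)\tag{1}$$
defines *centred coordinates* $\xi$ at $a$. Cauchy estimates on hyperbolic balls are taken in these coordinates. By (1), a ball of fixed radius about $a$ contains, and is contained in, a set of the form
$$|\zeta_1-\alpha|+|\zeta'|^2<\mathrm{const}\cdot e^{-2r_0(a)}.\tag{2}$$

By polarization, the curvature tensor of $M$ is within $C\varepsilon$ of the complex hyperbolic one. In particular, $M$ is a Cartan–Hadamard manifold with sectional curvature in $[-5,-\frac12]$. The smooth function $\psi_p=\log\cosh d(p,\cdot)$ satisfies
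$$\nabla^2\psi_p=g-d\psi_p^{\,2}+(d\psi_p\circ J)^2+O(\varepsilon).\tag{3}$$
To see this, work along a radial geodesic $c$. Let $\Lambda$ be the parallel operator on $\dot c^\perp$ equal to $2$ on $J\dot c$ and to $1$ on its complement. Riccati comparison places the Hessian of the distance between the operators $(\Lambda\pm C\varepsilon)\coth((\Lambda\pm C\varepsilon)r)$. Since $0\le\partial_\lambda(\lambda\coth\lambda r)\le1$, this gives (3).

Consequently $\frac12\omega\le i\partial\bar\partial\psi_p\le2\omega$, and $M$ and its geodesic balls are Stein.

**Lemma 1.** *Let $\mathcal L\to M$ be a Hermitian holomorphic line bundle with curvature bounded by $C$. Suppose every unit ball carries a holomorphic frame of length between $C^{-1}$ and $C$. For every $\kappa\ge0$ there are $s\ge1$ and $C_\kappa$ as follows. On any ball $W=B(p,t)$, every smooth bounded $\bar\partial$-closed $\mathcal L$-valued $(0,1)$-form $\beta$ equals $\bar\partial u$, where $u$ depends linearly on $\beta$ and*
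$$|u(x)|\le C_\kappa\sup_{y\in W}e^{s(d(p,x)-d(p,y))-\kappa d(x,y)}|\beta(y)|\qquad\text{for }x\in B(p,t-1).$$

*Proof.* We use the twisting argument of Berndtsson–Charpentier [BC]. By volume comparison, choose $\kappa'>\kappa$ with $\int_Me^{-2(\kappa'-\kappa)d(x,\cdot)}\le C$. Put $\varphi=2s\psi_p$ and $\chi=2\kappa'\psi_x$. Let $u$ be the minimal solution in $L^2(W,e^{-\varphi})$.

Then $ue^{-\chi}$ is orthogonal to the holomorphic sections in $L^2(W,e^{-\varphi+\chi})$. For large $s$, the weight $\varphi-\chi$ gives $\mathcal L\otimes K_M^{-1}$ curvature at least $s\omega/2$. Hörmander's estimate therefore gives
$$\int_W|u|^2e^{-\varphi-\chi}\le\frac Cs\int_W|\beta-u\bar\partial\chi|^2e^{-\varphi-\chi}.$$
Since $|d\chi|\le2\kappa'$, for large $s$ we may absorb the term containing $u$. This yields $\int|u|^2e^{-\varphi-\chi}\le\int|\beta|^2e^{-\varphi-\chi}$.

On a Kähler manifold, functions satisfy $d^*dv=2d^*\bar\partial v$. Apply the local boundedness theorem [GT, Theorem 8.17] in normal coordinates and a holomorphic frame. It gives
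$$|u(x)|\le C\big(\|u\|_{L^2(B(x,1))}+\sup\nolimits_{B(x,1)}|\beta|\big).$$
Combine the two estimates, using $|\psi_p-d(p,\cdot)|\le\log2$. ∎

**Lemma 2.** *Let $T:B(a,R+1)\to\mathbb B$ be holomorphic with $|d_0(T\zeta,Ta)-d_0(\zeta,a)|\le\delta$, where $\delta$ is small. Then on $B(a,R)$ the map $T$ is within hyperbolic distance $C_R\delta$ of an automorphism.*

*Proof.* We may assume $a=Ta=0$, so that $|T|^2=|\zeta|^2+O(\delta)$. We shall shrink the ball slightly several times.

Expand $T=\sum T_k$ into homogeneous terms. Averaging over circles gives $\sum|T_k(v)|^2\lambda^{2k}=\lambda^2+O(\delta)$ for unit vectors $v$. Divide by $\lambda^2$ and compare the radii $\lambda$ and $\lambda/2$. This gives $\sum_{k\ge2}|T_k(v)|^2\lambda^{2k}=O(\delta)$ and $|T_1v|^2=1+O(\delta)$. After a unitary change, $T=\zeta+X$, where $X=O(\sqrt\delta)$ and the linear part of $X$ is $O(\delta)$.

Hence $2\operatorname{Re}\langle X,\zeta\rangle=|T|^2-|\zeta|^2-|X|^2=O(\delta)$. Taking Fourier coefficients on circles gives $\langle T_k(\zeta),\zeta\rangle=O(\delta)$, uniformly in $k\ge2$.

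The $j$th component of $T_k$ is holomorphic and equals $\partial_{\bar\zeta_j}\langle T_k,\zeta\rangle$. Average it against a radial bump function and integrate by parts. We get $T_k=O(\delta)$ uniformly in $k$. By homogeneity these bounds can be summed on a smaller ball. ∎

Fix $o\in M$. Put $r=d(o,\cdot)$, $M_t=\{r<t\}$ and $a_x=(\tanh r(x),0)\in\mathbb B$.

**Lemma 3.** *For every $x\in M$ there is a holomorphic embedding $\iota_x:B(a_x,3R)\to M$ with $\iota_x(a_x)=x$, whose image contains $B(x,3R-1)$, such that:*

(a) *$C^{-1}g_0\le\iota_x^*g\le Cg_0$. Up to additive errors $C_R\varepsilon$, the map $\iota_x$ preserves distances, satisfies $r\circ\iota_x=r_0$, and takes the geodesic from $a_x$ towards $0$ to the geodesic from $x$ towards $o$.*

(b) *If $d(x,y)\le R$ and $T=\iota_y^{-1}\iota_x$, there is $U\in U(n)$ with $d_0(T\zeta,U\zeta)\le C_R\varepsilon$ on $B(a_x,R)$.*

*Proof.* Choose a unitary map $I:T_{a_x}\mathbb B\to T_xM$ taking $\nabla\psi_0$ to $\nabla\psi_o$. Put $E=\exp_x\circ I\circ\exp_{a_x}^{-1}$. Compare the Jacobi equations in parallel unitary frames. This shows that $dE$ is within $C_R\varepsilon$ of a unitary map on $B(a_x,5R)$.

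By (3), along corresponding geodesics from $x$ and $a_x$, the fields $\nabla\psi_o$ and $\nabla\psi_0$ satisfy the same first order equation up to $O(\varepsilon)$. By Gronwall's inequality, both $\psi_o$ and $|\nabla\psi_o|=\tanh r$ agree with their models up to $C_R\varepsilon$. The function $\log\cosh t+\tanh t$ has derivative at least $1$, so $|r\circ E-r_0|\le C_R\varepsilon$.

The map $\phi_0=\gamma_{a_x}^{-1}E^{-1}$ satisfies $|\bar\partial\phi_0|\le C_R\varepsilon$. Lemma 1 gives a holomorphic map $\phi$ with $\phi(x)=0$ and $|\phi-\phi_0|\le C_R\varepsilon$ on $B(x,4R+1)$. The restriction of $\phi$ to $B(x,4R)$ has degree one over each point of $B(0,4R-1)$. These fibres are compact analytic subsets of a Stein manifold, hence finite. Local degrees are positive, so each fibre is a single point. Thus $\iota_x=\phi^{-1}\gamma_{a_x}^{-1}$ is a holomorphic embedding within $C_R\varepsilon$ of $E$.

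The bound $\iota_x^*g\le Cg_0$ follows from the Ahlfors–Schwarz lemma. The reverse bound is the Cheng–Yau gradient estimate, applied on unit balls to the components of $\iota_x^{-1}$ in centred coordinates. This proves (a).

By (a) and Lemma 2, $T$ is within $C_R\varepsilon$ of an automorphism $\gamma$, and $|r_0\circ\gamma-r_0|\le C_R\varepsilon$ on $B(a_x,R)$. If $r(x)\le2$, then $\gamma$ moves $0$ by at most $C_R\varepsilon$, and (b) follows.

Suppose $r(x)>2$. The function $\psi_0\circ\gamma-\psi_0$ is pluriharmonic and at most $C_R\varepsilon$ in size, so its gradient at $a_x$ is at most $C_R\varepsilon$. Thus $d\gamma$ takes the radial unit vector at $a_x$ to the radial unit vector at $\gamma a_x$, up to $C_R\varepsilon$. Over each sphere about $0$, the group $U(n)$ acts transitively on unitary frames with radial first vector. So some $U^{-1}\gamma$ moves a frame at $a_x$ by at most $C_R\varepsilon$, which gives (b). ∎

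## 3. Almost linear sections

Since $M$ is contractible and Stein, there is a holomorphic line bundle $\mathcal L$ with $\mathcal L^{n-1}=K_M^{-1}$. On the image of $\iota_x$, choose a frame $\sigma_x$ with $\sigma_x^{n-1}=(\iota_x)_*(\partial_1\wedge\dots\wedge\partial_n)$. Multiply the norm induced by $g$ on $\mathcal L$ by $e^{-(n+1)\psi_o/(n-1)}$. Then $C^{-1}\le|\sigma_x|\le C$ and the curvature is bounded, so Lemma 1 applies to $\mathcal L$.

A section $F$ of $\mathcal L\otimes\mathbb C^n$ is represented in the chart $\iota_x$ and frame $\sigma_x$ by a $\mathbb C^n$-valued function $F_x$. In the setting of Lemma 3(b), on $B(a_x,R-1)$,
$$F_x(\zeta)=j(\zeta)F_y(T\zeta),\qquad |j-j_0|\le C_R\varepsilon,\tag{4}$$
where $j_0$ is a constant of modulus one. Indeed $j^{1-n}=\det dT$. In centred coordinates $U^{-1}T$ is $C_R\varepsilon$-close to the identity, and $\det d\gamma_a$ is a constant times $(1+\alpha\xi_1)^{-n-1}$.

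For $\zeta\in\mathbb B$ define a norm on $\mathbb C^n$ by
$$\|v\|_\zeta^2=|v|^2+\frac{|v\wedge\zeta|^2}{1-|\zeta|^2}.$$
This family is $U(n)$-invariant. It satisfies $\|\zeta\|_\zeta=|\zeta|$ and
$$\|v\|_{a_x}^2=|v_1|^2+\cosh^2r(x)\,|v'|^2.$$
If $d_0(\zeta,\tilde\zeta)\le1$, then $|\zeta-\tilde\zeta|\le Cd_0(\zeta,\tilde\zeta)\sqrt{1-|\zeta|^2}$, and therefore
$$\|\cdot\|_{\tilde\zeta}\le C\|\cdot\|_\zeta,\qquad\|\zeta-\tilde\zeta\|_\zeta\le Cd_0(\zeta,\tilde\zeta).\tag{5}$$
For a linear map $P$, the operator norm satisfies
$$\|P\|_b\le C\sup_{\zeta\in B(b,1/2)}\|P\zeta\|_b.\tag{6}$$
To see this for $b=(\alpha,0)$, evaluate $P$ on the first axis and at the points $b+c\sqrt{1-\alpha^2}\,e_i$ with $i\ge2$.

**Definition.** A holomorphic section $F$ is *$\eta$-linear at $x$*, with matrix $A_x\in GL_n(\mathbb C)$, if
$$\|A_x^{-1}F_x(\zeta)-\zeta\|_\zeta\le\eta\qquad\text{on }B(a_x,2).$$
We then put $N_x(v)=\|A_x^{-1}v\|_{a_x}$. No bound is imposed on $A_x$.

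**Lemma 4.** *There are $\eta_0>0$ and $\kappa$, depending only on $n$, such that for $\eta\le\eta_0$ the following hold.*

(a) *Let $Q\subset B(a_x,R-3)$ be geodesically convex of diameter at most $D$, and let $b\in Q$. Suppose $F$ is $\eta$-linear at every point of $\iota_x(Q)$. Then there is a matrix $A$ with*
$$\|A^{-1}F_x(\zeta)-\zeta\|_b\le C_D(\eta+C_R\varepsilon)\ \text{ on }Q,\qquad\|A^{-1}\cdot\|_b\asymp N_{\iota_x(b)}.$$

(b) *If $F$ is $\eta$-linear at every point of $\overline{M_t}$, then $N_x\le Ce^{\kappa d(x,y)}N_y$ there, for any choice of the matrices.*

*Proof.* Put $\eta'=\eta+C_R\varepsilon$. For $b\in Q$, set $y=\iota_x(b)$ and $A(b)=j_0A_yU$. By (4) and (5), $\|A(b)^{-1}F_x-\zeta\|_b\le C\eta'$ on $B(b,3/2)$, and $\|A(b)^{-1}\cdot\|_b\asymp N_y$.

Let $d_0(b,\tilde b)\le1$ and put $P=A(b)^{-1}A(\tilde b)-1$. Compare the two expressions for $F_x$ on $B(b,1/2)$ and use (6). This gives $\|P\|_b\le C\eta'(1+\|P\|_b)$, so $\|P\|_b\le C\eta'$ when $\eta_0$ is small. Both statements follow by chaining along geodesics. ∎

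## 4. A global almost linear section

**Proposition 5.** *There are constants $L\geq 5$, $C_*\geq1$ and $C_{**}$, depending only on $n$, such that the following holds with $R=4L$, $\eta=C_{**}\varepsilon$ and $\varepsilon$ small. Let $t\ge2L$. Let $F$ be holomorphic on $M_{t+3}$, $\eta_0$-linear where $r\le t$, and $\eta$-linear where $t-2L\le r\le t$. Then there is a holomorphic section $F^+$ on $M_{t+3L+3}$ such that:*

(i) *$F^+$ is $\eta$-linear where $t+L\le r\le t+3L$;*

(ii) *$F^+$ is $C_*\eta$-linear where $t-L\le r\le t+3L$;*

(iii) *if $r(x)<t-L$, then $\|A_x^{-1}(F_x^+-F_x)(\zeta)\|_\zeta\le\eta\, e^{r(x)-t+L}$ on $B(a_x,2)$.*

*Proof.* Take $\kappa$ from Lemma 4, then $s$ from Lemma 1, then an integer $m\ge2s+2$. The constants $C$ below may depend on these, but **not on $L$**. Write $\eta'=\eta+C_R\varepsilon$.

For $x\notin\overline{M_t}$, put $N_x=N_{\bar x}$, where $\bar x$ is the nearest point of $\overline{M_t}$. This projection is $1$-Lipschitz, so the inequality of Lemma 4(b) holds on all of $M$.

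*Step 1: local extensions.* Put $\rho=\tanh(t-2)$ and
$$Dh(\zeta)=\rho^{-1}h(\rho\zeta),\qquad S=1-(1-D)^m=\sum_{k=1}^mc_kD^k.$$
The operator $S$ fixes linear maps and commutes with $U(n)$. It uses only the values of $h$ on $\{r_0<t-2\}$.

For $r(x)<t+3L+5$, define a holomorphic section $G^x$ on $V_x=\iota_x(B(a_x,2))$. If $r(x)<t-L$, let $G^x=F$. Otherwise let $G^x$ be represented by $SF_x$.

Suppose $r(x)\ge t-L$. Let $b$ be the point on the positive first axis with $r_0(b)=\min(r(x),t-1)$. Writing $a_x=(\alpha,0)$, we have $1-\rho^k\alpha\asymp\max(1-\alpha,1-\rho)$. So $d_0(\rho^ka_x,b)\le C$ for $1\le k\le m$. Dilations do not increase hyperbolic distances. Hence, for a suitable $C_1$, the convex set
$$Q_x=B(b,C_1)\cap\{r_0\le t-1\}$$
contains the unit balls about all points $\rho^k\zeta$ with $\zeta\in B(a_x,2)$ and $1\le k\le m$.

For large $L$, the set $Q_x$ lies in $B(a_x,R-3)$, and $\iota_x(Q_x)\subset\{t-2L\le r\le t\}$. In particular $G^x$ is well defined. Lemmas 3(a) and 4 give
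$$F_x=A(\zeta+f),\qquad\|f\|_b\le C\eta'\text{ on }Q_x,\qquad\|A^{-1}\cdot\|_b\asymp N_x.\tag{7}$$

*Step 2: the old error contracts.* We claim that, for $r(x)\ge t-L$,
$$G^x\text{ is }C\eta'\min(1,e^{t-r(x)})\text{-linear at }x,\tag{8}$$
with a matrix $A'$ satisfying $\|A'^{-1}\cdot\|_{a_x}\le Ce^{3L}N_x$.

Put $h=Sf$, so that $SF_x=A(\zeta+h)$. If $r(x)\le t+C_2$ for a fixed $C_2$, the claim follows from (7) with $A'=A$.

For larger $r(x)$, consider the set
$$\Pi=\{|\zeta_1-\alpha|<ce^{-2t},\ |\zeta'|<ce^{-t}\},$$
which may extend outside $\mathbb B$. By (2), $\rho^k\Pi\subset B(\rho^ka_x,1)\subset Q_x$. Thus $h$ is holomorphic on $\Pi$, with $\|h\|_b\le C\eta'$. Define a linear map by
$$P\zeta=\frac{\zeta_1}\alpha h(a_x)+\sum_{i\ge2}\zeta_i\,\partial_ih(a_x).$$
Cauchy's estimates give $\|P\|_b\le C\eta'$. If $C_2$ is large, $B(a_x,2)$ lies in the concentric half of $\Pi$. On this ball, Taylor's formula and (2) give
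$$\|h(\zeta)-P\zeta\|_b\le C\eta'e^{2t}\big(|\zeta_1-\alpha|+|\zeta'|^2\big)\le C\eta'e^{2(t-r(x))}.$$
Take $A'=A(1+P)$. Then $A'^{-1}SF_x-\zeta=(1+P)^{-1}(h-P\zeta)$. Since $\|\cdot\|_\zeta\le Ce^{r(x)-t}\|\cdot\|_b$ on $B(a_x,2)$, the claim follows.

*Step 3: the extensions almost agree.* We claim that on $V_x\cap V_y$,
$$N_x(G^x-G^y)\le\delta:=C\eta'e^{-2mL}+C_R\varepsilon.\tag{9}$$
If both $r(x)$ and $r(y)$ are less than $t-L$, the difference vanishes.

If both are at least $t-L$, then by (4) the difference is represented by
$$\sum_kc_k\rho^{-k}\big[j(\rho^k\zeta)F_y(T\rho^k\zeta)-j(\zeta)F_y(\rho^kT\zeta)\big].$$
Since $U$ commutes with dilations, Lemma 3(b) gives
$$d_0(T\rho^k\zeta,\rho^kT\zeta)\le d_0(T\rho^k\zeta,U\rho^k\zeta)+d_0(U\zeta,T\zeta)\le C_R\varepsilon.$$
By (7), $N_y(F_y)\le C$ on the unit ball about $\rho^kT\zeta$. Cauchy's estimate and (4) now bound the sum by $C_R\varepsilon$.

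Finally, suppose $r(y)<t-L\le r(x)$. Then $r(x)\le t-L+5$, and the difference is represented by $-A(1-D)^mf$. By (7), the function $\lambda\mapsto e^{-\lambda}f(e^\lambda\zeta)$ is holomorphic, with norm at most $C\eta'$, for $|\lambda|\le ce^{-2(t-L)}$. Up to sign, $(1-D)^mf(\zeta)$ is its $m$th finite difference with step $\log\rho=O(e^{-2t})$. This difference has norm at most $C\eta'e^{-2mL}$, which proves (9).

*Step 4: correction.* Choose a smooth partition of unity $\chi_i$ subordinate to balls $B(x_i,1)$, with bounded overlap and $|d\chi_i|\le C$. On $W=M_{t+3L+4}$ put $F^*=\sum\chi_iG^{x_i}$. Then $F^*=F$ on $M_{t-L-1}$. By (9), on $V_x\cap W$,
$$N_x(F^*-G^x)+N_x(\bar\partial F^*)\le C\delta.$$

Solve $\bar\partial u=\bar\partial F^*$ componentwise by Lemma 1. By linearity, the estimate of that lemma applies to $l\circ u$ for every linear functional $l$ of $N_x$-norm one. Its factor $e^{-\kappa d(x,y)}$ cancels the factor in Lemma 4(b). Hence
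$$N_x(u(x))\le C\delta\,e^{s(r(x)-t+L)}\qquad\text{on }M_{t+3L+3}.$$

Set $F^+=F^*-u$. By (8), at a point with $t-L\le r(x)\le t+3L$, the section $F^+$ is linear up to an error
$$C\eta'\min(1,e^{t-r(x)})+C\delta e^{(4s+3)L}.$$
For $r(x)<t-L$, the left side of (iii) is at most $C\delta e^{r(x)-t+L}$. Since $m\ge2s+2$,
$$\delta e^{(4s+3)L}\le C\eta e^{-L}+C_R\varepsilon.$$
Choose $L$ so large that the terms $C\eta e^{-L}$ total at most $\eta/2$. Then choose $C_{**}$ so large that the terms $C_R\varepsilon$ total at most $\eta/2$. For small $\varepsilon$, statements (i)–(iii) follow. ∎

**Proposition 6.** *There is a holomorphic section $F$ of $\mathcal L\otimes\mathbb C^n$ on $M$ which is $C\varepsilon$-linear at every point.*

*Proof.* Put $t_i=(3i+2)L$. Let $F^0$ be represented by the identity map in the chart $\iota_o$. By Lemma 3(b) and (4), it is $\eta$-linear on $\overline{M_{t_0}}$, provided $C_{**}$ was chosen large enough. Define $F^{i+1}=(F^i)^+$, using $t=t_i$.

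Fix $x$, and let $i$ be the first index with $r(x)<t_i-L$. By (ii), or by construction if $i=0$, the section $F^i$ is $C_*\eta$-linear at $x$. Keep its matrix fixed from then on. By (iii), the later changes are bounded by a geometric series of sum at most $2\eta$.

Together with (i), this shows inductively that every $F^i$ is $(C_*+2)\eta$-linear on $\overline{M_{t_i}}$. If $(C_*+2)\eta\le\eta_0$, the iteration continues indefinitely. By (iii) it converges locally uniformly. ∎

## 5. Proof of Theorem A

The radius $R$ is now fixed. By Lemma 4(a), the linear approximation at $x$ holds on $B(a_x,6)$ with error $O(\varepsilon)$. Multiplying $F$ by a constant matrix, we arrange that $F_o=\zeta+O(\varepsilon)$ on $B(0,6)$. Then $F$ has exactly one zero $o'$ in $M$. This zero is nondegenerate, and $d(o,o')=O(\varepsilon)$.

For a line $\ell\subset\mathbb C^n$ through $0$, put
$$\Sigma_\ell=\{x:F(x)\in\mathcal L_x\otimes\ell\}.$$
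These closed sets cover $M$, and two distinct ones meet only at $o'$. Fix $\ell$ and write $\Sigma=\Sigma_\ell$. All estimates below are uniform in $\ell$.

**Step 1: local description.** Let $x\in\Sigma$.

* If $r(x)\ge1$, use the chart $\iota_x$ and put $a=a_x=(\alpha,0)$. Multiplying the matrix $A$ on the right by a map $1+P$ with $\|P\|_a=O(\varepsilon)$, we arrange that $Aa=F_x(a)$.
* If $r(x)<1$, use the chart $\iota_o\circ A$. Here $A\in SU(n)$ is chosen so that $Ae_1\in\ell$ and $x$ has first coordinate $\alpha\ge0$. Put $a=(\alpha,0)$.

In both cases $F$ is represented by $Af$, where $A^{-1}\ell=\mathbb Ce_1$ and $\|f-\zeta\|_a=O(\varepsilon)$ on $B(a,4)$. Write $f=(f_1,f')$. Then $\Sigma=\{f'=0\}$, and in centred coordinates
$$\frac{1+\alpha\xi_1}{\sqrt{1-\alpha^2}}\,f'=\xi'+O(\varepsilon).$$
So in $B(a,3)$ the set $\Sigma$ is cut out transversally. It is a holomorphic graph $\xi'=O(\varepsilon)$ over $\xi_1$, and
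$$\det(\partial f'/\partial\zeta')=1+O(\varepsilon).\tag{10}$$

Let $\mathcal D_x$ be the part of this graph with $|\xi_1|<\tanh2$. It is centred at $x$. Give it the metric $h_x=|d\xi_1|^2/(1-|\xi_1|^2)^2$. By Lemma 3 and Cauchy's estimates, these metrics are comparable to $g|_\Sigma$ and agree on overlaps up to a factor $1+O(\varepsilon)$.

**Step 2: $\Sigma$ is a disc.** Put $\tilde\psi=\sum\chi_i\cdot(\psi_0\circ\iota_{x_i}^{-1})$, using $\iota_o$ in place of $\iota_{x_i}$ when $r(x_i)\le4$. This function is proper and equals $\psi_0\circ\iota_o^{-1}$ on $M_3$. By Lemma 3(b), near the centre of every chart it equals $\psi_0+O(\varepsilon)$ in the hyperbolic $C^1$ norm.

By Step 1, $\tilde\psi|_\Sigma$ has no critical point with $r\ge1$, and $\Sigma\cap\{\tilde\psi\le\log\cosh\frac32\}$ is a closed disc. The gradient flow shows that $\Sigma$ is diffeomorphic to an open disc.

The curvature of $g|_\Sigma$ is at most $-3$. By uniformization and the Ahlfors–Schwarz lemma, there is a biholomorphism $z:\Sigma\to\mathbb D$ with $z(o')=0$. Moreover, the metric $h=|dz|^2/(1-|z|^2)^2$ satisfies $h\ge c\,g|_\Sigma$.

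**Step 3: the Poincaré metric of $\Sigma$.** Write $h=e^{2v_x}h_x$ on $\mathcal D_x$. The last inequality bounds $v_x(x)$ from below. The Schwarz lemma for $\mathcal D_x\subset\Sigma$ bounds it from above. Thus $\mu=\sup_x|v_x(x)|\le C$, and $|v_x|\le\mu+C\varepsilon$ on $\mathcal D_x$.

Both metrics have curvature $-4$, so
$$\Delta_{h_x}v_x=4(e^{2v_x}-1)=q\,v_x$$
for a function $q\ge c>0$. Compare with the radial solution of $\Delta_{h_x}w=cw$. This gives $|v_x(x)|\le\vartheta(\mu+C\varepsilon)$ with a fixed $\vartheta<1$. Hence $\mu\le C\varepsilon$. Interior estimates then give $v_x=O(\varepsilon)$ in $C^2$ near $x$.

Writing $v=v_x$, the Schwarzian derivative of $z$ with respect to $\xi_1$ therefore satisfies
$$\operatorname{Sch}z(x)=2\big(v_{\xi_1\xi_1}-v_{\xi_1}^2\big)(x)=O(\varepsilon).\tag{11}$$
At $x=o'$ we also have $|z_{\xi_1}|=e^v=1+O(\varepsilon)$ and $z_{\xi_1\xi_1}/z_{\xi_1}=2v_{\xi_1}=O(\varepsilon)$.

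**Step 4: definition of $\Phi$.** The curve $\Sigma_\ell$ is the transverse zero set of a section of $\mathcal L\otimes(\mathbb C^n/\ell)$. Adjunction gives
$$K_{\Sigma_\ell}=(K_M\otimes\mathcal L^{n-1})|_{\Sigma_\ell}\otimes\det(\mathbb C^n/\ell)=\mathcal O_{\Sigma_\ell}\otimes\ell^*.$$
So $\Sigma_\ell$ carries a canonical nowhere vanishing $\ell$-valued holomorphic one-form. It depends holomorphically on $\ell$. In the notation of Step 1 it is
$$\theta_\ell=\frac{Ae_1}{\det A}\,\frac{d\zeta_1}{\det(\partial f'/\partial\zeta')}.\tag{12}$$
Since $\Sigma_\ell$ is a disc, we can define
$$\Phi(x)=\int_{o'}^x\theta_\ell\in\ell\qquad\text{for }x\in\Sigma_\ell.$$

Near $o'$, use the coordinates $w=F_o(\zeta)$. The curves are then straight lines. By Cramer's rule, $\theta_\ell=\mathcal J(w)\,dw|_\ell$ with $\mathcal J=\det(\partial\zeta/\partial w)$. Thus $\Phi=w\int_0^1\mathcal J(\tau w)\,d\tau$ is holomorphic near $o'$.

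Away from $o'$, the curves are the fibres of the holomorphic submersion $[F]:M\setminus\{o'\}\to\mathbb P^{n-1}$. Join a given point to this neighbourhood of $o'$ by a path in its fibre, and cover the path by finitely many product charts. Integrating in these charts shows that $\Phi$ is holomorphic at the given point.

**Step 5: univalence and the image.** Identify $\ell$ isometrically with $\mathbb C$, and put $\lambda=\Phi\circ z^{-1}:\mathbb D\to\mathbb C$. By (1), (10) and (12), on $\mathcal D_x$ we have
$$\frac{d\Phi}{d\xi_1}=\mathrm{const}\cdot\frac{1+O(\varepsilon)}{(1+\alpha\xi_1)^2}.$$
Hence the Schwarzian of $\Phi|_\Sigma$ with respect to $\xi_1$ is $O(\varepsilon)$ at $x$. By (11) and the chain rule,
$$(1-|z|^2)^2\,|\operatorname{Sch}\lambda(z)|\le C\varepsilon\qquad\text{on }\mathbb D.$$
Nehari's theorem [Ne] says that a locally univalent function on $\mathbb D$ is univalent if this quantity is at most $2$. So $\Phi$ is injective on each $\Sigma_\ell$. Distinct curves map to distinct lines, so $\Phi$ is injective on $M$.

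At $x=o'$ we have $A\in SU(n)$ and $\alpha=O(\varepsilon)$. Therefore $|\lambda'(0)|=1+O(\varepsilon)$ and $\lambda''(0)=O(\varepsilon)$. The function $p=\lambda''/\lambda'$ satisfies $p'=\operatorname{Sch}\lambda+p^2/2$. For a suitable $C'$ and small $\varepsilon$, comparison along radii gives $|p(z)|\le C'\varepsilon/(1-|z|)$. Integrating twice,
$$\Big|\frac{\lambda(z)}{\lambda'(0)}-z\Big|\le\int_0^1\big((1-\tau)^{-C'\varepsilon}-1\big)\,d\tau\le C\varepsilon.$$
By this bound and Rouché's theorem, $\lambda(\mathbb D)$ lies between the discs of radii $1\pm C\varepsilon$. This holds for every $\ell$, so
$$(1-C\varepsilon)\mathbb B\subset\Phi(M)\subset(1+C\varepsilon)\mathbb B.$$
Finally, $\Phi(o)=O(\varepsilon)$. A translation and a dilation complete the proof. ∎

**Proof of Corollary B.** Part 1 is Theorem A applied to the universal cover.

For part 2, let $c_M\le k_M$ be the Carathéodory and Kobayashi metrics. Theorem A gives $k_M\le(1+C\varepsilon)c_M$. The Ahlfors–Schwarz lemma gives $|\cdot|_g\le(1+C\varepsilon)k_M$. Ni's Schwarz lemma [N, Theorem 1.2] applies to a complete Kähler manifold with $H\ge-K$ and bisectional curvature bounded below. It says that holomorphic maps to the disc of curvature $-4$ satisfy $|df|^2\le K/4$. Hence $c_M\le(1+C\varepsilon)|\cdot|_g$.

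For part 3, Theorem A gives $1-\operatorname{sq}(M)\le C\varepsilon(M)$. The converse is known. If $\operatorname{sq}(M)$ is near $1$, the Bergman metric is complete [Y]. Its holomorphic sectional curvature differs from that of the ball by $O(1-\operatorname{sq}(M))$, by monotonicity of the Bergman minimum integrals [Z]. ∎

## 6. Proof of Theorem C

Changing cone angles goes back to Mostow–Siu [MS] and Gromov–Thurston [GTh]. The complex hyperbolic branched covers of [ST, GH] multiply the angle by an integer. We multiply it by $(k+1)/k$.

**The orbifold.** Let $k\ge5$ be prime and let $E=\mathbb Q(e^{2\pi i/k})$. Choose a real algebraic integer $\beta>0$ in $E$ which is negative under every other embedding of the real subfield. Put
$$q=|x_1|^2+\dots+|x_n|^2-\beta|x_0|^2.$$
The other conjugates of $q$ are definite, so $U(q,\mathcal O_E)$ is a cocompact arithmetic lattice in $U(n,1)$. Let $\Lambda$ be its principal congruence subgroup of a large level $N$. This subgroup is torsion free. Let $\varrho$ multiply $x_1$ by $e^{2\pi i/k}$. Put $\Gamma=\langle\varrho\rangle\ltimes\Lambda$ and $Z=\{\zeta_1=0\}\subset\mathbb B$.

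For $\gamma\in\Lambda$, put $c=q(\gamma e_1,e_1)\in1+N\mathcal O_E$. By Cauchy–Schwarz, $c$ has modulus at most $1$ at the definite places, and $c=1$ forces $\gamma e_1=e_1$. If $c\ne1$, taking the norm of $c-1$ gives $N^{k-1}\le2^{k-3}|c-1|^2$. So $\cosh d_0(Z,\gamma Z)=|c|$ is large.

For large $N$, distinct translates of $Z$ are therefore more than $4$ apart. The image $\bar Z$ of $Z$ in $X=\Gamma\backslash\mathbb B$ is a compact ball quotient. It has an embedded tubular neighbourhood of radius $2$, with local coordinates $(\zeta_1^k,\zeta')$.

Give $X$ a new orbifold structure by using the uniformizing coordinate $u$ along $\bar Z$, where $u^{k+1}=\zeta_1^k$. Leave the structure unchanged elsewhere.

**The metric.** On the tube we use the Calabi ansatz. Put $t=\log\big(|\zeta_1|^2/(1-|\zeta'|^2)\big)$ and take the potential $-\log(1-|\zeta'|^2)+f(t)$. The resulting form is invariant under the stabilizer of $Z$.

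Write $\tau=1+f'(t)$ and $f''(t)=\varphi(\tau)>0$. Consider a unit vector whose vertical and horizontal parts have squared lengths $a$ and $b$. Differentiating the potential at $\zeta'=0$, in the coordinates $(\log\zeta_1,\zeta')$, gives
$$H=-2\varphi''a^2+8\,\frac{\varphi-\tau\varphi'}{\tau^2}\,ab-4\,\frac{\tau+\varphi}{\tau^2}\,b^2.$$
The metric $g_0$ corresponds to $\varphi=\tau(\tau-1)$, with $\tau=\cosh^2d_0(\cdot,Z)$.

Fix a smooth function $\chi$ on $[1,\infty)$ with $0\le\chi\le\tau-1$, equal to $\tau-1$ near $1$ and to $0$ for $\tau\ge2$. Take
$$\varphi=\tau(\tau-1)-\frac{\chi(\tau)}{k+1}.$$
Solve $d\tau/dt=\varphi(\tau)$ so that the metric equals $g_0$ where $\tau\ge2$. Then $H=-4+O(1/k)$.

Put $\nu=k/(k+1)$. Near $\tau=1$ the solution is $f=-\log(1-c_0e^{\nu t})$ up to an additive constant, with $c_0>0$. Here $e^{\nu t}=|u|^2(1-|\zeta'|^2)^{-\nu}$. So the metric is smooth and positive definite in the coordinates $(u,\zeta')$.

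For large $k$ we have obtained a compact Kähler orbifold with $|H+4|\le\varepsilon$ and negative sectional curvature. Complete nonpositively curved orbifolds are developable [BH, III.$\mathcal G$.2]. Its universal cover $M$ is therefore a complete simply connected Kähler manifold with a discrete cocompact group of holomorphic isometries.

**$M$ is not the ball.** Along a totally geodesic hypersurface of $\mathbb B$, the first Chern form of the normal bundle is $1/n$ times that of the tangent bundle. The original orbifold structure thus shows that the normal bundle of $\bar Z$ in the underlying space $X$ has real Chern class $\frac knc_1(\bar Z)$.

Suppose $M$ were biholomorphic to $\mathbb B$. Each lift of $\bar Z$ is fixed pointwise by an automorphism of order $k+1$, so it would be totally geodesic for $g_0$. The same Chern class would then equal $\frac{k+1}nc_1(\bar Z)$. This is impossible, because $c_1(\bar Z)<0$. ∎
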